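# Multiplicity one for (Sp₂ₙ₊₂ₘ, Sp₂ₙ × Sp₂ₘ) and (SOₙ,ₙ, GLₙ), and a counterexample to the regularity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(\mathrm{Sp}_{2n+2m},\mathrm{Sp}_{2n}\times \mathrm{Sp}_{2m})$, $(\mathrm{SO}_{n,n},\mathrm{GL}_n)$ and $(\mathrm{O}_{n,n},\mathrm{GL}_n)$ are Gelfand pairs over every $p$-adic field and over $\mathbb R$. We also show that the Aizenbud–Gourevitch regularity conjecture, recently proved over $\mathbb C$, is false over every $p$-adic field.

## 1. Introduction

Let $F$ be a local field of characteristic zero. We identify algebraic groups with their $F$-points. Over $\mathbb R$, distributions are tempered and representations are Casselman–Wallach.

Let $\theta$ be an involution of a reductive group $G$. Put $H=G^\theta$, $\sigma(g)=\theta(g)^{-1}$ and $s(g)=g\sigma(g)$. Let $\mathfrak g^\sigma$ be the $(-1)$-eigenspace of $\theta$, and let $\mathfrak q=\mathfrak g^\sigma/(\mathfrak g^\sigma)^H$. An element $\gamma\in G$ is *admissible* if $\mathrm{Ad}\,\gamma$ commutes with $\theta$, preserves every closed $H$-orbit in $\mathfrak g^\sigma$, and its square acts on $\mathfrak g^\sigma$ as an element of $H$. Following [AG09], the pair $(G,H)$ is called:

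- *Gelfand* if $\dim\mathrm{Hom}_H(\pi,\mathbb C)\le1$ for every irreducible admissible $\pi$;
- *good* if $\sigma$ preserves every closed double coset $HgH$;
- *GK* if $\sigma$ fixes every $H$-bi-invariant distribution on $G$;
- *regular* if every admissible $\gamma$ that fixes all $H$-invariant distributions on the non-nilpotent part of $\mathfrak q$ fixes all $H$-invariant distributions on $\mathfrak q$.

Aizenbud and Gourevitch conjectured that every good pair is GK and that every symmetric pair is regular [AG09, §7.5, Conjectures 3 and 4].

### Previous results

The Gelfand property is known for $(\mathrm{GL}_{2n},\mathrm{Sp}_{2n})$ [HR], for $(\mathrm{GL}_{n+m},\mathrm{GL}_n\times \mathrm{GL}_m)$ [JR, AG09], and for $(\mathrm{Sp}_{4n}(F),\mathrm{Sp}_{2n}(E))$ with $E/F$ a quadratic extension of $p$-adic fields [Zh10]. Regularity was proved for many families in [AG09, AG10, Aiz].

Those methods do not cover $(\mathrm{Sp}_{4n},\mathrm{Sp}_{2n}\times\mathrm{Sp}_{2n})$ and $(\mathrm{SO}_{2n},\mathrm{GL}_n)$, which Rubio [Ru] records as well-known difficult cases. In 2026, Li–Xiao–Yu [LXY] and Ge [Ge] settled the case $F=\mathbb C$: complex symmetric pairs are regular, and the connected ones are Gelfand.

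For these two families in general rank, over $p$-adic fields and $\mathbb R$, the multiplicities were known to be finite [De, vdB]. To my knowledge multiplicity one was open, as were the two conjectures over these fields.

### New results

**Theorem A.** *Let $F$ be a $p$-adic field or $\mathbb R$. For all $n,m\geq 1$, the pairs*
$$(\mathrm{Sp}_{2n+2m},\ \mathrm{Sp}_{2n}\times \mathrm{Sp}_{2m}),\qquad(\mathrm{SO}_{n,n},\ \mathrm{GL}_n),\qquad(\mathrm O_{n,n},\ \mathrm{GL}_n)$$
*are regular, GK and Gelfand.*

**Theorem B.** *Let $E/F$ be a quadratic extension of $p$-adic fields. There is an involution of $G=\mathrm{GSp}_4\times\mathrm{GL}_1$, with $H\cong \mathrm{SL}_2(E)\times F^\times$, such that $(G,H)$ is good but neither regular nor GK. Thus both conjectures fail over every $p$-adic field.*

*If $E/F$ is unramified and the residue field of $F$ has order odd or equal to $2$, then some irreducible unitary representation $\pi$ of $G$ has $\dim\mathrm{Hom}_H(\pi,\mathbb C)\ge2$.*

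The example uses a central torus. I make no claim about the conjectures for simple groups, or for general real pairs.

Theorem A rests on a linear statement. Let $M_d$ be the space of $d\times d$ matrices and $\mathrm{Alt}_r$ the space of alternating $r\times r$ matrices. For even $d$, let $\mathrm{Sp}_d$ be the isometry group of $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in M_d$.

**Theorem C.** *Let $F$ be a $p$-adic field or $\mathbb R$.*

1. *Every distribution on $M_d$ invariant under $X\mapsto h_1Xh_2^t$, for $h_1,h_2\in \mathrm{Sp}_d$, is invariant under transposition.*
2. *Every distribution on $\mathrm{Alt}_r^2$ invariant under $(A,B)\mapsto(gAg^t,g^{-t}Bg^{-1})$, for $g\in\mathrm{GL}_r$, is invariant under $(A,B)\mapsto(B,A)$.*
3. *Every $\mathrm{Sp}_d$-conjugation-invariant distribution on the self-adjoint operators of $(F^d,J)$ is $\mathrm{GSp}_d$-invariant.*

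Part 3 is auxiliary, and is classical in the $p$-adic case.

### Method

The starting point is the idea of [AG12]. There a Jacquet functor is replaced by the bimodule $\mathcal S(G/U)$, the space $G/U$ is described by injections and surjections, and composing these maps turns Gelfand–Kazhdan symmetry into a question about matrices of prescribed rank.

We apply this idea recursively. We factor a matrix of fixed rank through its image, take coinvariants in the other order, and recompose. This passes back and forth between parts 1 and 2 of Theorem C while the size decreases. On nilpotent orbits it is the column removal of Kraft and Procesi [KP].

In [AG12] the involution preserves every orbit. Here it does not, and some of the strata that it moves carry invariant distributions. The new step is to show that their antisymmetric combinations never extend to the boundary. A Jacquet module computation (§3) shows that there is always an obstruction. The obstruction comes from the cocycle $\mathrm{val}\circ\det$, which the involution negates (§4).

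## 2. Tools

In §§2–4 the field $F$ is $p$-adic. We write $\mathcal S(X)$ for locally constant compactly supported functions, and $V_G$ for coinvariants. We use the following known results.

**(T1)** [BZ76, §6] Let an algebraic group $K$ act on a variety $X$. Let $\tau$ be an automorphism of $X$ that normalizes the action and whose square acts as an element of $K$. If $\tau$ preserves every $K$-orbit, it fixes every $K$-invariant distribution.

**(T2)** [Sch] Similar self-adjoint operators on a symplectic space are conjugate under the symplectic group.

**(T3)** [HR] An irreducible smooth representation $\pi$ of $\mathrm{GL}_{2h}$ has $\dim\pi_{\mathrm{Sp}_{2h}}\le1$.

Theorem C(3) for $p$-adic $F$ follows at once from (T1) and (T2).

Let $H_i(G,\cdot)$ be the left derived functors of coinvariants on smooth representations (see [BD]). Besides the long exact sequence, we need three standard properties.

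**(H1)** The Hochschild–Serre sequence
$$H_1(G,V)\to H_1(G\times K,V)\to H_1(K,V_G)\to0$$
is exact. Applying it in both orders shows that $H_1(G,V)\to H_1(G,V_K)$ is onto whenever $H_1(K,V_G)=0$.

**(H2)** Let $f:X\to T$ be a continuous $G$-invariant map of $l$-spaces. Then $H_i(G,\mathcal S(X))$ is the space of compactly supported sections of a sheaf on $T$ with stalks $H_i(G,\mathcal S(f^{-1}(t)))$. This holds because homology commutes with direct summands and direct limits.

**(H3)** If $K\subset G$ is closed and both groups are unimodular, then $H_i(G,\mathrm{ind}_K^G\rho)=H_i(K,\rho)$, naturally in $\rho$. The dual of $H_1(K,\mathbb C)$ is the space of locally constant homomorphisms $K\to\mathbb C$.

Let $\mathrm{Inj}_{D,r}$ be the set of $D\times r$ matrices of rank $r$. A superscript $\le b$ or $<b$ on a space of square matrices is a condition on the corank.

**Lemma 2.1.** *Push-forward of measures, with Lebesgue measures on source and target, gives isomorphisms*
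$$\mathcal S(\mathrm{Inj}_{D,r})_{\mathrm{Sp}_D}\cong\mathcal S(\mathrm{Alt}_r^{\le D-r})\qquad\text{via }P\mapsto P^tJP,\tag{1}$$
$$\mathcal S(\mathrm{Inj}_{r,d}^2)_{\mathrm{GL}_r}\cong\mathcal S(M_d^{\le r-d})\qquad\text{via }(P,Q)\mapsto P^tQ.\tag{2}$$
*In (2) the action is $g(P,Q)=(gP,g^{-t}Q)$. The stabilizer of $(P,Q)$ is unimodular and is an extension of $\mathrm{GL}_k$ by a unipotent group, where $k=r-d-\operatorname{corank}(P^tQ)$. On it, $\det$ is the determinant of $\mathrm{GL}_k$, up to inversion.*

*Proof.* Both maps are surjective submersions. The fibres of the first are single orbits by Witt's theorem.

For the second, normalize $P=\binom10$ and write $Q=\binom X{Q'}$. The condition on $Q'$ is that it be injective on $\ker X$. The stabilizer of $P$ acts by $Q'\mapsto aQ'+nX$, with $a\in\mathrm{GL}_{r-d}$ and $n$ arbitrary. This gives transitivity on the fibres and the structure of the stabilizer.

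Both actions preserve Lebesgue measure. Hence each fibre has an invariant measure, the stabilizers are unimodular, and integration identifies the coinvariants of each fibre with $\mathbb C$. Now apply (H2). ∎

## 3. A Jacquet module computation

For a vector space $T$, let $I_T(x,u)$ be the space of locally constant functions $f$ on the injective maps $\iota:F^x\to T$ such that
$$f(\iota a)=|\det a|^{-u}f(\iota)\qquad(a\in\mathrm{GL}_x).$$
This is the space of sections of a line bundle on the Grassmannian $\mathrm{Gr}_x(T)$.

**Lemma 3.1.** *Let $T_0$ be symplectic of dimension $2h$, and put $\mathrm{Sp}=\mathrm{Sp}(T_0)$.*

1. *The space $I_{T_0}(x,2h-x-1)_{\mathrm{Sp}}$ has dimension at most one, and is zero for odd $x$.*
2. *For odd $x$, the space $I_{T_0}(x,2h-x+1)_{\mathrm{Sp}}$ has dimension at most one.*
3. *For $x\le h$, the line bundle of $I_{T_0}(x,2h-x+1)$ restricts to the density bundle on the isotropic Grassmannian.*

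*Proof.* The orbits on $\mathrm{Gr}_x(T_0)$ are indexed by the dimension $k\le x$ of the radical, and $k\equiv x \pmod 2$. Each orbit contributes at most one dimension to the coinvariants. It contributes only if the line bundle is its density bundle.

For $k>0$, the stabilizer is $(\mathrm{GL}_k\times \mathrm{Sp}_{x-k}\times\mathrm{Sp}_{2h-x-k})\ltimes U$. Here $U$ is the unipotent radical of the parabolic subgroup stabilizing the radical. The modulus on $\mathrm{GL}_k$ is $|\det|^{2h-k+1}$, so the condition is $u=2h-k+1$. All three statements follow. ∎

**Proposition 3.2.** *Let $T$ have dimension $2b>0$ and carry an alternating form with radical $R$. Let $\Gamma$ be the group of isometries of $T$ that fix $R$ pointwise. Then every $\Gamma$-invariant functional on $I=I_T(b,b+1)$ is supported on the isotropic subspaces.*

*Proof.* Put $c=\dim R$ and $2h=2b-c$. We may assume $h>0$. Then $\Gamma=\mathrm{Sp}_{2h}\ltimes N$, where $N$ is the unipotent radical of the stabilizer of $R$ in $\mathrm{GL}(T)$.

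Let $\bar I$ be the space of sections over the isotropic locus. We must show that the surjection $I_\Gamma\to\bar I_\Gamma$ is injective. We compare the composition factors of both sides as representations of $\mathrm{GL}(R)=\mathrm{GL}_c$. All $N$-coinvariants are normalized in the usual way.

*Step 1: segments.* Write $[x,y]$ for the character $|\det|^{(x+y)/2}$ of $\mathrm{GL}_{y-x+1}$, and $\times$ for normalized induction. By convention $[x,x-1]$ is the unit, and $[x,y]=0$ for $y<x-1$.

By [Ze], a product of two nested segments is irreducible. A product of two linked segments has two distinct composition factors, one of which is the product of their union and their intersection.

If two segments have lengths $x$ and $2h-x$ and midpoints $u_1$ and $u_2$, their product is $I_{F^{2h}}(x,h+u_1-u_2)$, up to a twist by a power of $|\det|$. Such twists are trivial on $\Gamma$. So we may take
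$$I=[1,b]\times[0,b-1].$$
Its composition factors are $\Xi=[1,b-1]\times[0,b]$ and one other, which we call $\Sigma$.

*Step 2: Jacquet modules.* For $i\in\mathbb Z$ put $i^*=c-1-i$ and
$$\alpha_i=[1,i]\times[0,i^*],\qquad \beta_i=[i+1,b]\times[c-i,b-1],\qquad \beta_i'=[i+1,b-1]\times[c-i,b].$$
By the geometric lemma [BZ77], $I_N$ has a filtration with graded pieces $\alpha_i\otimes\beta_i$. Likewise $\Xi_N$ has one with graded pieces $\alpha_i\otimes\beta_i'$.

The $i$-th piece of $I_N$ comes from the subspaces $W$ with $\dim(W\cap R)=i$. It is obtained by integrating along the fibres of the map $W\mapsto(W\cap R,\ (W+R)/R)$, which are the $N$-orbits. When nonzero, and up to twist,
$$\beta_i=I_{T/R}(x,2h-x+1)\ \text{ with }x=b-i,\qquad \beta_i'=I_{T/R}(x,2h-x-1)\ \text{ with }x=b-1-i.\tag{3}$$

Let $\mathcal I=\{i: c/2\le i\le\min(b,c)\}$. Every nonzero piece in either filtration has index $i$ or $i^*$ for a unique $i\in\mathcal I$.

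Fix $i\in\mathcal I$. By Step 1, $\alpha_{i^*}$ is irreducible or zero. In the Grothendieck group,
$$\alpha_i=\lambda_i+\alpha_{i^*},\qquad\beta_i=\mu_i+\beta_{i^*},$$
where $\lambda_i\neq\alpha_{i^*}$ is irreducible and $\mu_i$ is irreducible or zero.

The central exponent of $\alpha_i$ is $\frac12\big(i(i+1)+i^*(i^*+1)\big)$, which is strictly increasing on $\mathcal I$. So the $\lambda_i$ and the nonzero $\alpha_{i^*}$, for $i\in \mathcal I$, are pairwise distinct.

For every $j$, the representations $\beta'_j$ and $\beta_{j^*}$ have the same class. Subtracting $\Xi_N$ from $I_N$ therefore gives
$$\Sigma_N=\sum_{i\in\mathcal I}(\alpha_i-\alpha_{i^*})\otimes(\beta_i-\beta_{i^*})=\sum_{i\in\mathcal I}\lambda_i\otimes\mu_i.\tag{4}$$
This is a special case of the ladder formula of [KL].

*Step 3: upper bound.* Coinvariants are right exact, so $I_\Gamma\le\Sigma_\Gamma+\Xi_\Gamma$ in the Grothendieck group. By (4) and (T3),
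$$\Sigma_\Gamma\le\sum_{i\in\mathcal I}\lambda_i.$$
By (3) and Lemma 3.1(1), the $j$-th piece of $\Xi_N$ contributes at most $\alpha_j$ to $\Xi_\Gamma$. It contributes nothing if $b-j$ is even.

Since $c$ is even, $i$ and $i^*$ have opposite parity. Hence $\alpha_{i^*}$ occurs at most once in $I_\Gamma$. If $b-i$ is even, $\lambda_i$ also occurs at most once.

If $b-i$ is odd, use the filtration of $I_N$ instead. There $\lambda_i$ occurs only in $\alpha_i\otimes\beta_i$, and $\dim(\beta_i)_{\mathrm{Sp}_{2h}}\le1$ by Lemma 3.1(2). In all cases, therefore,
$$I_\Gamma\le\sum_{i\in\mathcal I}(\lambda_i+\alpha_{i^*})=\sum_{i\in\mathcal I}\alpha_i.$$

*Step 4: lower bound.* A subspace $W$ is isotropic exactly when its image in $T/R$ is. So $\bar I_N$ has graded pieces $\alpha_i\otimes\bar\beta_i$ for $i\in\mathcal I$, where $\bar\beta_i$ is the restriction of $\beta_i$ to the isotropic Grassmannian.

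The central characters of the $\alpha_i$ are distinct, so this filtration splits as a representation of $\mathrm{GL}_c\times\mathrm{Sp}_{2h}$. By Lemma 3.1(3), integration is a nonzero invariant functional on each $\bar\beta_i$. Thus $\bar I_\Gamma\ge\sum_{i\in\mathcal I}\alpha_i$.

Comparing with Step 3 shows that $I_\Gamma\to\bar I_\Gamma$ is an isomorphism. ∎

## 4. Theorem C over p-adic fields

Write $\tau$ for the involution in part 1 or part 2. Call a locally closed set, stable under the group and $\tau$, *symmetric* if $\tau$ acts trivially on the coinvariants of its Schwartz space. By right exactness, a set is symmetric if it has a finite filtration by stable open subsets with symmetric strata.

For $0\le b\le r$ with $b\equiv r\pmod 2$, put
$$\Omega_{r,b}=\{(A,B)\in\mathrm{Alt}_r^2:\ \max(\operatorname{corank}A,\operatorname{corank}B)=b\}.$$

**Lemma 4.1.** *Fix $r$, and suppose that all $\Omega_{r,b}$ are symmetric. Then the rank $r$ stratum of $M_D$ is symmetric for every even $D\ge r$.*

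*Proof.* The map $(P,Q)\mapsto PQ^t$ makes $\mathrm{Inj}_{D,r}^2$ a principal $\mathrm{GL}_r$-bundle over this stratum, for the action $(Pg^t,Qg^{-1})$. Transposition lifts to the swap of $P$ and $Q$.

Take coinvariants under $\mathrm{Sp}_D^2$ first, using (1). The group $\mathrm{GL}_r$ preserves both $dP\,dQ$ and $dA\,dB$, so no character appears. The coinvariants of the stratum are therefore $\mathcal S\big((\mathrm{Alt}_r^{\le D-r})^2\big)_{\mathrm{GL}_r}$, compatibly with $\tau$. The set $(\mathrm{Alt}_r^{\le D-r})^2$ is stratified by the $\Omega_{r,b}$ with $b\le D-r$. ∎

Parts 1 and 2 of Theorem C now follow from the next statement.

**Proposition 4.2.** *Every $\Omega_{r,b}$ is symmetric.*

*Proof.* We use induction on $r$. Put $G=\mathrm{GL}_r$.

If $b=0$, the operator $AB$ is self-adjoint for the symplectic form $B$. By (T2), the orbit of $(A,B)$ is determined by the similarity class of $AB$. Since $BA$ is similar to $AB$, (T1) applies.

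Let $b>0$ and $d=r-b$. By induction and Lemma 4.1,
$$M_d^{\le b}\text{ and }M_d^{<b}\text{ are symmetric.}\tag{5}$$
Inside $\Omega=\Omega_{r,b}$ define
$$Y=\{\operatorname{corank}A=b\},\qquad Z=Y\cap\tau Y,\qquad Y^\circ=Y\setminus Z.$$
Then $Y$ and $Z$ are closed, and $\Omega\setminus Z$ is the disjoint union of the open sets $Y^\circ$ and $\tau Y^\circ$. We obtain a $\tau$-equivariant exact sequence
$$H_1(G,\mathcal S(Z))\xrightarrow{\ \partial\ }\mathcal S(Y^\circ)_G\oplus\mathcal S(\tau Y^\circ)_G\to\mathcal S(\Omega)_G\to\mathcal S(Z)_G\to0.\tag{6}$$
The first component of $\partial$ is the boundary map $\partial_Y$ of the pair $Z\subset Y$.

We introduce the spaces
$$\tilde Z=\mathrm{Inj}_{r,d}^2,\qquad \hat Y=\mathrm{Inj}_{r,d}\times\mathrm{Alt}_r^{\le b}.$$
The map $(P,Q)\mapsto(PJP^t,QJQ^t)$ makes $\tilde Z$ a principal $K_1\times K_2$-bundle over $Z$, where $K_1=K_2=\mathrm{Sp}_d$. Likewise $(P,B)\mapsto(PJP^t,B)$ makes $\hat Y$ a principal $K_1$-bundle over $Y$. Let $\hat Y^\circ$ and $\hat Z$ be the preimages of $Y^\circ$ and $Z$, so that $\hat Z=\tilde Z/K_2$.

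By (2), $\mathcal S(\tilde Z)_G=\mathcal S(M_d^{\le b})$, and the swap of $P$ and $Q$ becomes transposition. Taking $K_1\times K_2$-coinvariants and using (5), we see that
$$\tau\text{ acts trivially on }\mathcal S(Z)_G.\tag{7}$$

**Claim 1.** *The involution $\tau$ acts by $-1$ on the image of $H_1(G,\mathcal S(\tilde Z))\to H_1(G,\mathcal S(Z))$.*

Put $v=\mathrm{val}\circ\det$. The involution $\tau$ acts on $G$ by $g\mapsto g^{-t}$, so it negates $v$. Define a representation of $G\rtimes\langle\tau\rangle$ on $\mathbb Ce_0\oplus\mathbb Ce_1$ by
$$ge_0=e_0,\qquad ge_1=e_1+v(g)e_0,\qquad\tau e_0=-e_0,\qquad\tau e_1=e_1.$$
Tensor this extension with $\mathcal S(\tilde Z)$. We obtain a connecting map
$$\kappa:H_1(G,\mathcal S(\tilde Z))\to\mathcal S(\tilde Z)_G=\mathcal S(M_d^{\le b}).$$
It commutes with $K_1\times K_2$, anticommutes with $\tau$, and comes from a map of sheaves on $M_d^{\le b}$.

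By (H3), its stalk at $X$ is the pairing $H_1(G_z,\mathbb C)\to\mathbb C$ with $v|_{G_z}$, where $z$ lies over $X$. Apply Lemma 2.1, with $k=b-\operatorname{corank}X$. If $k=0$, the source is zero. If $k>0$, the locally constant homomorphisms $G_z\to\mathbb C$ form a line spanned by $v$, so the stalk map is an isomorphism.

Hence $\kappa$ identifies $H_1(G,\mathcal S(\tilde Z))$ with $\mathcal S(M_d^{<b})$. By (5), $\tau$ acts by $-1$ on $H_1(G,\mathcal S(\tilde Z))_{K_1\times K_2}$. The map in the claim is $\tau$-equivariant and factors through this space.

**Claim 2.** *The map $H_1(G,\mathcal S(\tilde Z))\to H_1(G,\mathcal S(\hat Z))$ is onto.*

By (H1) it suffices to show that $H_1(K_2,\mathcal S(M_d^{\le b}))=0$. Stratify by rank. By Witt's theorem, the $K_2$-orbits in a stratum are the fibres of the continuous map that records the linear relations among the rows and their Gram matrix.

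Each stabilizer is an extension of a symplectic group by a unipotent group, so it is generated by compact subgroups. It is therefore unimodular and has no nonzero locally constant homomorphism to $\mathbb C$. The claim follows from (H2) and (H3).

**Claim 3.** *The map $\mathcal S(\hat Y^\circ)_G\to\mathcal S(\hat Y)_G$ is zero.*

Put $D=r+b$. On $\mathcal X=\mathrm{Inj}_{r,d}\times\mathrm{Inj}_{D,r}$ let $g(P,\iota)=(gP,\iota g^{-1})$, and write $\varphi^g=\varphi\circ g$. By (1), push-forward along $B=\iota^tJ\iota$ gives an isomorphism
$$\mathcal S(\mathcal X)_{\mathrm{Sp}_D}\to\mathcal S(\hat Y),\qquad\varphi\mapsto\bar\varphi.$$
The Jacobians of $\iota\mapsto\iota g$ and $B\mapsto g^tBg$ are $|\det g|^D$ and $|\det g|^{r-1}$. Hence
$$\overline{\varphi^g}=|\det g|^{b+1}\,\bar\varphi^{\,g}.$$

The group $G$ acts freely and properly on $\mathcal X$. The map $\varphi\mapsto\int_G\varphi^g|\det g|^{-b-1}dg$ therefore identifies $\mathcal S(\hat Y)_G$ with the $\mathrm{Sp}_D$-coinvariants of the space of locally constant functions $f$ on $\mathcal X$ that have compact support modulo $G$ and satisfy
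$$f(gP,\iota g^{-1})=|\det g|^{b+1}f(P,\iota).$$

The quotient $\mathcal X/G$ consists of pairs $(j,E)$. Here $j=\iota P\in\mathrm{Inj}_{D,d}$, and $E=\operatorname{im}\iota$ is an $r$-dimensional subspace containing $\operatorname{im}j$. For fixed $j$, the functions above form the space $I_{F^D/\operatorname{im}j}(b,b+1)$.

Put $T=(\operatorname{im}j)^\perp$ and $W=E^\perp\subset T$. These have dimensions $2b$ and $b$. The space $E/\operatorname{im}j$ is dual to $T/W$, so
$$\det(E/\operatorname{im}j)\cong\det W\otimes(\det T)^{-1}.$$
By Witt's theorem, the stabilizer of $j$ in $\mathrm{Sp}_D$ acts on $T$ through the whole group $\Gamma$ of Proposition 3.2. This group acts trivially on $\det T$. So the space of functions for fixed $j$ is $I_T(b,b+1)$ as a representation of $\Gamma$.

Now localize along $j^tJj\in\mathrm{Alt}_d$. By (H2) and (H3), the stalks of $\mathcal S(\hat Y)_G$ are the spaces $I_T(b,b+1)_\Gamma$.

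The radical of $B$ corresponds to $E\cap W$. So $\operatorname{corank}B=b$ exactly when $W$ is isotropic, and $\hat Y^\circ$ corresponds to the non-isotropic $W$. By Proposition 3.2, the map in the claim vanishes on every stalk.

**End of the proof.** By Claim 3, the boundary map $H_1(G,\mathcal S(\hat Z))\to\mathcal S(\hat Y^\circ)_G$ is onto. Combine this with Claim 2 and with integration over $K_1$, which commutes with boundary maps. It follows that the composite
$$H_1(G,\mathcal S(\tilde Z))\to H_1(G,\mathcal S(Z))\xrightarrow{\ \partial_Y\ }\mathcal S(Y^\circ)_G$$
is onto.

By Claim 1, every $y\in\mathcal S(Y^\circ)_G$ is therefore $\partial_Yw$ for some $w$ with $\tau w=-w$. Then $\partial w=(y,-\tau y)$. So the whole $(-1)$-eigenspace of the second term of (6) maps to zero in $\mathcal S(\Omega)_G$. Together with (7), this shows that $\tau$ acts trivially on $\mathcal S(\Omega)_G$. ∎

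## 5. Theorem C over the reals

We adapt to real groups the Gaussian argument used over $\mathbb C$ in [LXY, Ge].

**Lemma 5.1.** *Let a Lie group $K$ act linearly on a Euclidean space $V$, and let $K_c\subset K$ be a compact subgroup acting orthogonally. Let $\tau$ be an orthogonal involution normalizing both actions. Let $\mathfrak i\subset\mathbb C[V]$ be the ideal generated by the quadrics $q_X(v)=\langle Xv,v\rangle$, for $X\in\operatorname{Lie}K$.*

*If $\tau$ acts trivially on $(\mathbb C[V]/\mathfrak i)^{K_c}$, then it fixes every $K$-invariant tempered distribution.*

*Proof.* Let $\xi$ be $K$-invariant with $\tau\xi=-\xi$, and put $\Phi(v)=e^{-\langle v,v\rangle/2}$. Polynomial multiples of $\Phi$ are dense in the Schwartz space. We show that $\xi(p\Phi)=0$ by induction on $\deg p$.

After averaging, we may assume that $p$ is $K_c$-invariant and $\tau p=-p$. The hypothesis then gives $p=\sum q_Xp_X$ with $\deg p_X\le\deg p-2$.

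The derivative of $p_X\Phi$ along the vector field $v\mapsto Xv$ is $(Xp_X-q_Xp_X)\Phi$, and $\xi$ kills it. Hence $\xi(p\Phi)=\sum\xi\big((Xp_X)\Phi\big)$, which is zero by induction. ∎

We use the standard Euclidean norms on matrices. In parts 1, 2 and 3 we take $K_c=\mathrm U(d/2)^2$, $\mathrm O(r)$ and $\mathrm U(d/2)$ respectively. The first fundamental theorems of invariant theory [Pr] give the trace generators listed below.

We also use an elementary observation. If $a^2$ and $b^2$ commute with $a$ and $b$, then every word in $a,b$ is, up to cyclic permutation, a monomial in $a^2,b^2$ times $a$, $b$ or $(ab)^l$ with $l\ge0$.

**Part 1.** Put
$$Z=\begin{pmatrix}0&X\\X^t&0\end{pmatrix},\qquad\mathbf J=\begin{pmatrix}J&0\\0&J\end{pmatrix},\qquad e=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The invariants are generated by $\operatorname{tr}w$ and $\operatorname{tr}(ew)$, for words $w$ in $Z$ and $\mathbf J$. Transposition of $X$ fixes the former and negates the latter. We show that $\operatorname{tr}(ew)\in\mathfrak i$.

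The symmetric elements of $\mathfrak{sp}_d$ are the symmetric matrices that anticommute with $J$. So modulo $\mathfrak i$, both $XX^t$ and $X^tX$ commute with $J$. That is, $Z^2$ commutes with $\mathbf J$.

Cyclic permutations of $w$ change $\operatorname{tr}(ew)$ only by a sign. So we may assume that $w$ is $Z^{2k}\mathbf J$, $Z^k$, or $Z^{2k}(Z\mathbf J)^l$ with $l>0$.

In the first case the trace vanishes, because $eZ^{2k}$ is symmetric and $\mathbf J$ is skew. Also $\operatorname{tr}e=0$. In the remaining cases $w=Uw'=w'U$, where $U=Z$ or $U=Z\mathbf J$ anticommutes with $e$. Moving $U$ around the trace gives $\operatorname{tr}(ew)=-\operatorname{tr}(ew)$.

**Part 2.** The invariants are generated by traces of words in $A$ and $B$. Modulo $\mathfrak i$ we have $A^2=B^2$. So the traces reduce to $\operatorname{tr}A^{2k+1}=0$, $\operatorname{tr}B^{2k+1}=0$ and
$$\operatorname{tr}\big(A^{2k}(AB)^l\big)=\operatorname{tr}\big(B^{2k}(BA)^l\big).$$
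All of these are fixed by the swap.

**Part 3.** Write a self-adjoint operator as $AJ$ with $A\in\mathrm{Alt}_d$. Modulo scalars and $\mathrm{Sp}_d$, it suffices to treat conjugation by $\eta=\mathrm{diag}(1_{d/2},-1_{d/2})$. This acts by $A\mapsto-\eta A\eta$.

The invariants are generated by traces of words in $A$ and $J$. Since $\eta J\eta=-J$, the involution multiplies the trace of a word of length $k$ by $(-1)^k$. Modulo $\mathfrak i$, the matrix $A^2$ commutes with $J$. So a word of odd length reduces to $\pm A^{2k+1}$ or $\pm A^{2k}J$, and both have trace zero.

Lemma 5.1 now proves Theorem C over $\mathbb R$. ∎

## 6. Proof of Theorem A

We use three results of Aizenbud and Gourevitch. They are also recalled in [AG10, §2].

**(D1)** If $HgH$ is closed, then $x=s(g)$ is semisimple [AG09, Proposition 7.2.1]. The pair of centralizers $(G_x,H_x)$ is called a *descendant*.

**(D2)** A good pair is GK if all its descendants, including itself, are regular [AG09, Theorem 7.4.5].

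**(D3)** A GK pair is Gelfand if $G$ has an anti-involution that preserves $H$ and every closed conjugacy class [AG09, Theorem 8.1.5 and Corollary 8.2.3].

Let $V$ be the underlying symplectic or quadratic space, with adjoint $*$. Then $\theta$ is conjugation by an involution $\varepsilon\in \mathrm{GL}(V)$. In the symplectic case $\varepsilon^*=\varepsilon$, and in the orthogonal case $\varepsilon^*=-\varepsilon$. In all cases $H$ is the centralizer of $\varepsilon$ in the full isometry group.

### Descendants

Let $x=s(g)$ be semisimple. Then $\varepsilon x\varepsilon=x^{-1}$ and $g\varepsilon g^{-1}=x\varepsilon$. There is an orthogonal $\varepsilon$-stable decomposition
$$V=V_+\oplus V_-\oplus\bigoplus_\alpha V_\alpha.$$
Here $V_\pm=\ker(x\mp1)$, and the $V_\alpha$ are the other isotypic components of $x+x^{-1}$.

On a given $V_\alpha$, put $L=F[x+x^{-1}]$ and $\delta=x-x^{-1}$. Then $L$ is a field of self-adjoint operators, and the form is the trace of an $L$-bilinear form $\langle\ ,\ \rangle_L$. The operator $\delta$ is invertible, skew-adjoint, and anticommutes with $\varepsilon$. So $L'=L[\delta]$ is a quadratic étale $L$-algebra, and $V_\alpha=U\oplus\delta U$, where $U$ is the fixed space of $\varepsilon$.

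The space $U$ is symplectic over $L$. Its form is $\langle u,u'\rangle_L$ in the symplectic case and $\langle\delta u,u'\rangle_L$ in the orthogonal case.

The commutant of $x$ on $V_\alpha$ is $L'\otimes_L\mathrm{End}_L(U)$. On it, $\theta$ is the conjugation of $L'/L$, and $*$ is that conjugation tensored with the symplectic adjoint. So $V_\alpha$ contributes $\mathrm{Sp}_L(U)$ to $H_x$, and it contributes $\delta\otimes\{\text{self-adjoint operators on }U\}$ to $\mathfrak g_x^\sigma$.

### The pair is good

We construct an isometry $y$ that commutes with $x$ and satisfies $y\varepsilon y^{-1}=x\varepsilon$.

- On $V_+$, take $y=1$.
- On $V_\alpha$, take $y=(1+x)\otimes a$, where $a\in\mathrm{GSp}_L(U)$ has similitude factor $(2+x+x^{-1})^{-1}$.
- On $V_-$, take an isometry that exchanges the two eigenspaces of $\varepsilon$.

The last choice is possible in the orthogonal case because the eigenspaces are dual Lagrangians. In the symplectic case, $\varepsilon$ and $x\varepsilon$ have equal traces on $V$ and on $V_+$, and both have trace zero on each $V_\alpha$. So $\varepsilon$ has trace zero on $V_-$, and its eigenspaces there are isometric.

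Now $g^{-1}y$ centralizes $\varepsilon$, so $y\in gH$ and $s(y)=x$. Also $s(\sigma(y))=y^{-1}xy=x$, so $\sigma(y)\in yH$. Hence $\sigma$ preserves $HgH$. By (D1), the pair is good.

### The descendants are regular

Let $\gamma\in G_x$ be admissible. Both $H_x$ and $\mathfrak g_x^\sigma$ are products over the summands of $V$, and $\gamma$ preserves each summand. We show that $\gamma$ fixes all invariant distributions on each factor.

Consider $V_\pm$. If it is orthogonal of dimension two, it contributes zero to $\mathfrak g_x^\sigma$. Otherwise $\gamma\varepsilon\gamma^{-1}\varepsilon$ centralizes the Lie algebra of the isometry group and is a scalar. So $\gamma\varepsilon\gamma^{-1}=\pm\varepsilon$.

With the plus sign, $\gamma$ acts as an element of $H_x$. With the minus sign, it exchanges the eigenspaces of $\varepsilon$. Modulo $H_x$ it is then the transposition of $F^d\otimes F^d$ in the symplectic case, and the swap of $\Lambda^2F^r\oplus(\Lambda^2F^r)^*$ in the orthogonal case. Theorem C(1) or C(2) applies.

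Consider $V_\alpha$. The Lie algebra spans $L'\otimes\mathrm{End}_L(U)$ over $L'$. So $\mathrm{Ad}\,\gamma$ commutes with $\theta$ on this whole algebra. It restricts to an automorphism of $\mathrm{End}_L(U)$ that commutes with the adjoint. By the Skolem–Noether theorem, it is conjugation by an element of $\mathrm{GSp}_L(U)$. If $L=\mathbb C$, this element lies in $\mathbb C^\times\mathrm{Sp}_L(U)$. Otherwise Theorem C(3) applies over $L$.

Testing against products of functions on the factors shows that $\gamma$ fixes every $H_x$-invariant distribution on $\mathfrak g_x^\sigma$. The same then holds on its stable direct summand $\mathfrak q$. So every descendant is regular, including the pair itself. By (D2), $(G,H)$ is GK.

### The pair is Gelfand

By [MVW, Ch. 4, I.2], an element of $\mathrm O(V)$ is conjugate to its inverse in $\mathrm O(V)$. An element of $\mathrm{Sp}(V)$ is conjugate to its inverse by a similitude of factor $-1$.

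So for $\mathrm O(V)$ we apply (D3) with $g\mapsto g^{-1}$. For $\mathrm{Sp}(V)$ we use $g\mapsto\eta g^{-1}\eta$, where $\eta$ is an involution of similitude factor $-1$ that commutes with $\varepsilon$.

For $\mathrm{SO}_{n,n}$ we use $g\mapsto wg^{-1}w$, where $w$ is an isometric involution that exchanges the two Lagrangians. Its determinant is $(-1)^n$. It suffices to show that each semisimple $g\in\mathrm{SO}(V)$ is inverted by an isometry of determinant $(-1)^n$.

Write $V=\ker(g-1)\oplus\ker(g+1)\oplus V'$. All three summands have even dimension. On $V'$, diagonalize the associated Hermitian form over $F[g]$ and conjugate the coordinates. This inverts $g$ and has determinant $(-1)^{\dim V'/2}$. On each of the other summands, choose any isometry whose determinant is $-1$ raised to half the dimension.

This proves Theorem A. ∎

## 7. Proof of Theorem B

Let $E=F(\sqrt a)$. Give $W=E^2$ the $F$-symplectic form $\mathrm{Tr}_{E/F}\det(v,w)$. Let $\varepsilon$ be multiplication by $\sqrt a$, and let $\nu$ be the similitude character. On $G=\mathrm{GSp}(W)\times F^\times$ define
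$$\theta(g,z)=\big(\varepsilon g\varepsilon^{-1},\ \nu(g)z^{-1}\big).$$
This is an involution, and
$$H=\{(zh,z):h\in\mathrm{SL}_2(E),\ z\in F^\times\},\qquad s(g,z)=\big(g\varepsilon g^{-1}\varepsilon^{-1},\ z^2\nu(g)^{-1}\big).$$

### Orbits

The space $\mathfrak g^\sigma$ is the sum of a central line and
$$\mathfrak q=\{Y\in\mathfrak{sp}(W):Y\text{ is }E\text{-antilinear}\}.$$
The formula $h_Y(v,w)=\det(v,Yw)$ identifies $\mathfrak q$ with the Hermitian forms on $E^2$, and $Y^2=-\det h_Y$. For $g\in\mathrm{GL}_2(E)$ with $\det g\in F^\times$,
$$h_{gYg^{-1}}(v,w)=\det g\cdot h_Y(g^{-1}v,g^{-1}w).\tag{8}$$

Over a $p$-adic field, nondegenerate Hermitian forms of a given dimension are classified by their determinant modulo norms. A unitary group contains elements with any prescribed determinant of norm one. Hence the $H$-orbits on $\mathfrak q$ are:

- the point $0$ and the level sets $\{\det h_Y=t\}$ for $t\ne0$, all of which are closed;
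- two orbits $O_+$ and $O_-$ of rank-one forms, whose nonzero values $h_Y(v,v)$ are norms and non-norms respectively. These are nilpotent and not closed.

### The pair is good

Let $x=g\varepsilon g^{-1}\varepsilon^{-1}$. Then $\varepsilon x\varepsilon^{-1}=x^{-1}=x^*$. So the $E$-linear part of $x$ is self-adjoint, hence a scalar $t\in E$, and its antilinear part $Y$ lies in $\mathfrak q$.

Since $\operatorname{tr}(x\varepsilon)=0$, we have $t\in F$. Since $xx^*=1$, we have $\det h_Y=1-t^2$. If $x$ is semisimple, then $Y=0$ or $\det h_Y\ne0$. So the $H$-conjugacy class of such an $x$ is determined by its trace $4t$.

For $u\in G$, the elements $s(u)$ and $s(\sigma(u))=u^{-1}s(u)u$ have the same second coordinate, and their first coordinates have the same trace. If $HuH$ is closed, they are semisimple by (D1), and hence $H$-conjugate. Thus $\sigma(u)\in HuH$.

### The pair is not regular

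Choose a non-norm $c\in F^\times$. Put $g_0=\mathrm{diag}(c,1)\in\mathrm{GL}_2(E)$ and $\gamma=(g_0,1)$.

The element $s(\gamma)=(1,c^{-1})$ is central, so $\mathrm{Ad}\,\gamma$ commutes with $\theta$. Also $g_0^2/c\in\mathrm{SL}_2(E)$. By (8), $\mathrm{Ad}\,\gamma$ preserves $\det h_Y$ and exchanges $O_+$ with $O_-$. So $\gamma$ is admissible. By (T1), it fixes all invariant distributions on the non-nilpotent set $\{\det h_Y\ne0\}$.

Let $\mu$ be the push-forward of Lebesgue measure under the proper map $(E^2)^*\to\mathfrak q$, $\ell\mapsto\ell\otimes\bar\ell$. It is an $H$-invariant Radon measure with support $O_+\cup\{0\}$. So $\gamma$ does not fix $\mu$, and the pair is not regular.

### The pair is not GK

For nilpotent $Y\in\mathfrak q$,
$$s(\gamma e^Y)=e^{2\mathrm{Ad}(\gamma)Y}s(\gamma),\qquad s\big(\sigma(\gamma e^Y)\big)=e^{2Y}s(\gamma).$$
So $\sigma$ exchanges the two double cosets $D_\pm=s^{-1}\big(\exp(O_\pm)s(\gamma)\big)$.

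Transport $\mu$ by $Y\mapsto e^Ys(\gamma)$ to $s(G)\cong G/H$. This gives an $H$-bi-invariant Radon measure on $G$ with support $D_+\cup\gamma H$. Its support is not $\sigma$-stable, so the pair is not GK.

### Multiplicity at least two

Let $E/F$ be unramified, and let $c$ be a uniformizer. Let $q$ be the order of the residue field of $F$.

If $q$ is odd or $q=2$, then $\mathrm{Sp}_4(\mathbb F_q)$ has an irreducible cuspidal representation with a nonzero $\mathrm{SL}_2(\mathbb F_{q^2})$-fixed vector. For odd $q$, take $\theta_{10}$ [Zh13, Example 4.3]. For $q=2$, take the sign character of $\mathrm{Sp}_4(\mathbb F_2)\cong S_6$. It is cuspidal because it is nontrivial on transvections, and it is trivial on the perfect group $\mathrm{SL}_2(\mathbb F_4)$.

Let $\rho$ be an irreducible representation of $\mathrm{GSp}_4(\mathbb F_q)$ whose restriction contains this one. Then $\rho$ is cuspidal and has a nonzero $\mathrm{SL}_2(\mathbb F_{q^2})$-invariant functional $\ell$.

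The lattice $\mathcal O_E^2$ is self-dual. Inflate $\rho$ to $K=F^\times\mathrm{GSp}(\mathcal O_E^2)$, with the scalar $c$ acting trivially. By [MP], the representation $\Pi=\mathrm{ind}_K^{\mathrm{GSp}(W)}\rho$ is irreducible and supercuspidal. It is unitary because $\rho$ is.

For $g\in\{1,g_0\}$ define
$$\Lambda_g(f)=\int_{\mathrm{SL}_2(E)}\ell\big(f(hg)\big)\,dh\qquad(f\in\Pi).$$
The integrand has compact support. Each $\Lambda_g$ is $\mathrm{SL}_2(E)$-invariant, since $g$ normalizes that group. If $f$ is supported on $Kg$, then
$$\Lambda_g(f)=\mathrm{vol}(\mathrm{SL}_2(\mathcal O_E))\,\ell(f(g)),$$
so $\Lambda_g\ne0$.

The functional $\Lambda_1$ depends only on the values of $f$ where $\mathrm{val}\,\nu$ is even, and $\Lambda_{g_0}$ only on those where it is odd. So they are linearly independent.

Let $\omega$ be the central character of $\Pi$. Both functionals are $H$-invariant on the irreducible unitary representation $\Pi\boxtimes\omega^{-1}$ of $G$. This proves Theorem B. ∎
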